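\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate,booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bK}{\mathbf K}
\newcommand{\bC}{\mathbf C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\newcommand{\gp}{\mathfrak g^\perp}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Nt}{\tilde\nabla}
\newcommand{\Un}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
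\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm O}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{A Berger theorem for the Einstein equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Several special and weak holonomy conditions single out families of Einstein
metrics that still depend locally on functions of $n-1$ variables, as the
general Einstein metric in dimension $n$ does. We show that the known
families are the only ones. Suppose a class of Riemannian Einstein metrics
satisfies some further polynomial identity, of any order, in the curvature
and its covariant derivatives. Then, outside a subclass depending on
functions of at most $n-2$ variables, its members are K\"ahler, half
conformally flat in dimension~4, nearly K\"ahler in dimension~6, of holonomy
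or weak holonomy $G_2$, or of holonomy $\Spin(7)$. No structure group is
assumed: it is recovered from the linearised equations. The result applies
to conditions on intrinsic torsion with no hypothesis of irreducibility,
invariance or parallelism.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Berger's list of Riemannian holonomy groups~\cite{Berger} is also a list of
ways to solve the Einstein equations. A holonomy group contained in
$\SU(m)$, $\Sp(m)\Sp(1)$ with $m\geqslant2$, $G_2$ or $\Spin(7)$ forces the
metric to be Einstein, and the K\"ahler condition reduces the equations to a
single scalar one. Gray's weak holonomy~\cite{Gray} adds two geometries of
the same kind, the nearly K\"ahler six-manifolds and the nearly parallel
$G_2$-manifolds.

Cleyton and Swann~\cite{CS} asked what else can be obtained by weakening the
holonomy condition. They considered irreducible $G$-structures whose torsion
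is parallel, or whose intrinsic torsion is invariant and skew-symmetric.
Apart from locally homogeneous spaces, they found only Gray's two
geometries. This leaves open whether other hypotheses would give new
families. One could allow more general torsion, or impose equations of
higher order that involve no $G$-structure at all.

Here we treat all such hypotheses together, and sort them by the size of
their space of local solutions. In the sense of Cartan, the general Einstein
metric in dimension $n\geqslant4$ depends on $n(n-3)$ functions of $n-1$
variables. K\"ahler--Einstein metrics and half conformally flat Einstein
four-manifolds depend on two such functions, and metrics of holonomy $G_2$
and $\Spin(7)$ on six and twelve; see~\cite{Bryant-status}. The systems for
Gray's geometries are involutive, with the same characters as those for
holonomy $\SU(3)$ and $G_2$~\cite{Conti}. So each of these overdetermined
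conditions lowers the number of free functions without lowering the number
of variables.

Our main result, Theorem~\ref{thm:main}, is that no other condition has this
property. \emph{If a class of Einstein metrics satisfies one polynomial
identity in $R,\nabla R,\nabla^2R,\dots$ that does not follow from the
Einstein equations, then its members belong to the families just listed,
except for a subclass depending on functions of at most $n-2$ variables.} In
odd dimensions other than seven, every additional identity therefore costs a
whole variable. Theorem~\ref{thm:G} gives the same conclusion for
$G$-structures with intrinsic torsion in a module $W$, under a mild
condition on the symbol. It covers all the torsion classes allowed by the
Einstein criterion of~\cite[\S3]{CS}. We do not classify the smaller
families. These include the hyperK\"ahler and quaternionic K\"ahler metrics
for $n\geqslant8$, the Sasaki--Einstein metrics and the homogeneous examples
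of~\cite{CS}.

The group has to be produced from the equations. For each complex null
covector $k$, the linearised Einstein equations have plane wave solutions,
whose amplitudes form a space $S_k$. A class of metrics selects a subspace
$E_k\subset S_k$. This subspace is parallel along null geodesics, and it
must remain so when the metric is perturbed by one of the selected waves.
The resulting condition on $E$ is algebraic, and is the counterpart of
Berger's criterion. For $n\geqslant5$ its non-trivial solutions correspond
to $\Un(m)$, $G_2$ and $\Spin(7)$.

Section~\ref{sec:jets} defines the size of a class and the bundle $E$.
Section~\ref{sec:lin} derives the algebraic condition, and
section~\ref{sec:alg} solves it. In section~\ref{sec:geo} we compute the
intrinsic torsion of the resulting $G$-structure, treat dimension four
separately, and prove the classification. Section~\ref{sec:G} applies it to
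torsion classes.

Parallel skew torsion with reducible holonomy is studied in~\cite{CMS,MS},
and Gray's own definition is examined further in~\cite{Alexandrov}. Closer
to our question is Bryant's study of algebraic curvature conditions within a
given holonomy class~\cite{Bryant-talk}. Symbols on the jet space of the
Einstein equations were used by Anderson and Torre~\cite{AT} to classify
generalised symmetries. The transport law for $E$ is an algebraic version of
Dencker's propagation of polarisation~\cite{Dencker}, and the filtration in
section~\ref{sec:lin} is a simple case of algebraic microlocalisation, as
in~\cite{Gabber}. We prove what we need of both.

\section{Curvature Jets and Classes of Einstein Metrics}\label{sec:jets}

Fix $n\geqslant4$ and $\lambda\in\R$. An \emph{Einstein manifold} will be a
connected, oriented Riemannian $n$-manifold with $\Ric=\lambda g$, not
necessarily complete. Such metrics are real analytic~\cite{DK}. Frames are
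oriented and orthonormal.

Put $V=\R^n$, extend the inner product $x\cdot y$ bilinearly to $V_\C$, and
write
\[
 (x\wedge y)v=(x\cdot v)y-(y\cdot v)x,\qquad x\odot y=x\otimes y+y\otimes x.
\]
Let $q(k)=k\cdot k$, and let $Q$ be the projective quadric $q=0$. For a null
vector $k\ne0$ put
\[
 N_k=k^\perp/\C k,\qquad S_k=S^2_0N_k .
\]
These are the fibres of bundles $N$ and $S$ over $Q$. We represent
$h\in S_k$ by a trace-free element of $S^2(k^\perp)$, regarded as a
symmetric endomorphism of $V_\C$. The formula
\[
 R_{k,h}(X,Y)=(k\cdot X)\,k\wedge hY-(k\cdot Y)\,k\wedge hX
\]
embeds $S_k$ in the space of complex Weyl tensors.

\subsection{Facts and Definitions}

Let $Y_r\subset S^rV\otimes S^2(\Lambda^2V)$ be the space of totally
trace-free tensors satisfying both Bianchi identities. It is the irreducible
$\Or(n)$-module with Young diagram $(r+2,2)$, and its complexification is
spanned by the \emph{plane waves} $k^r\otimes R_{k,h}$. Let $w_r$ be the
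component of $\nabla^rR$ in $Y_r$. We use three standard facts. The first is
the formal integrability of the Einstein equations; see~\cite{Gasqui}
and~\cite[\S8]{Jentsch}. The second follows from the Bianchi and Ricci
identities. The third is the jet isomorphism theorem~\cite[Ch.~8]{FG}.

\begin{enumerate}[{\bf Fact} 1:]
\item On Einstein manifolds, $\nabla^rR-w_r$ is a universal polynomial in
 $w_0,\dots,w_{r-1}$. Every value of $(w_0,\dots,w_r)$ occurs.
\item On Einstein manifolds, $\sum_a\nabla_a\nabla_aw_r$ is a polynomial in
 $w_0,\dots,w_r$.
\item The $j$-jet at a point of a coframe $e$ on $\R^n$ is equivalent to
 three independent data: the components of $R,\dots,\nabla^{j-2}R$; the
 $(j+1)$-jet of the change to normal coordinates; and the $j$-jet of the
 rotation to the radially parallel coframe. The correspondence is polynomial
 in both directions, once $\det e$ is inverted.
\end{enumerate}

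Let $\cO_r$ be the ring of real polynomials in $w_0,\dots,w_r$, and
$\cO=\bigcup\cO_r$. Its elements are functions on the frame bundle of each
Einstein manifold. The standard horizontal vector fields give derivations
$\nabla_a$ of $\cO$. Each $A\in\so(n)$ gives a derivation $\rho(A)$, with
$\rho(A)w_r=A\cdot w_r$.

\begin{definition}
A \emph{class} $\cC$ is any collection of Einstein manifolds. Its ideal
$I(\cC)$ consists of the elements of $\cO$ that vanish on all frames of all
its members. We say that $\cC$ \emph{satisfies a curvature identity} if
$I(\cC)\neq0$, and that $\cC$ is \emph{irreducible} if $I(\cC)$ is prime. We
write $d_r(\cC)$ for the dimension of the Zariski closure of the set of
values of $(w_0,\dots,w_r)$ on $\cC$.
\end{definition}

The $r$-jets of one function of $p$ variables form a space of dimension
$r^p/p!+O(r^{p-1})$. We therefore say that $\cC$ \emph{depends on functions
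of at most $p$ variables} if $d_r(\cC)=O(r^p)$.

\begin{lemma}\label{lem:noether}
Every class is a finite union of irreducible classes.
\end{lemma}

\begin{proof}
Give the collection of Einstein manifolds the topology whose closed sets are
defined by subsets of $\cO$. By Fact~3, the ideal $I(\cC)$ determines, and
is determined by, the ideal $\mathfrak P$ of differential polynomials in
$e^a_i$ that vanish on all local orthonormal coframes $e^a=\sum e^a_i\,dx^i$
of members of $\cC$, in all charts. This is a radical differential ideal.
Such ideals satisfy the ascending chain condition, by the Ritt--Raudenbush
theorem~\cite{Kolchin}. So the topology is Noetherian, and $\cC$ is a finite
union of topologically irreducible subsets. Their ideals are prime: by
analyticity, if a product vanishes on the frame bundle of a manifold, then
so does one of the factors.
\end{proof}

\subsection{The Polarisation of a Class}

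Let $\cC$ be irreducible, with ideal $\p$. Write $K_r$ and $K$ for the
fraction fields of $\cO_r/(\p\cap\cO_r)$ and $\cO/\p$. They are formally
real, and $\nabla_a$ and $\rho(A)$ act on $K$.

Evaluating on plane waves, we regard elements of $Y^*=\bigoplus Y_r^*$ as
linear forms on $S_k$ depending polynomially on $k$. Then $Y^*$ is a
finitely generated, torsion-free graded module over $\R[k]/(q)$, with
generic fibre $S_k^*$. The \emph{symbol} of $f\in\cO_r$ is
$s_r(f)=\partial f/\partial w_r\in\cO_r\otimes Y_r^*$. By Fact~1,
\[
 s_{r+1}(\nabla_af)=k_a\,s_r(f).
\]
So the symbols of the elements of $\p$ span a graded $K[k]$-submodule
$\fa\subset K\otimes Y^*$. Put $\cM=(K\otimes Y^*)/\fa$.

\begin{definition}
The \emph{polarisation} of $\cC$ is the subbundle $E\subset S$ annihilated
by $\fa$. It is defined over $K$, on a Zariski open subset of $Q$.
\end{definition}

As $\p$ is invariant under $\SO(n)$, the bundle $E$ depends equivariantly on
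the frame.

\begin{proposition}\label{prop:pol}
Let $\cC$ be an irreducible class with polarisation $E$.
\begin{enumerate}[\upshape(i)]
\item $d_r(\cC)=2\,(\operatorname{rank}E)\,r^{n-1}/(n-1)!+O(r^{n-2})$.
\item If $\p\ne0$, then $E\ne S$.
\item The module $\fa$ is preserved by $\sum k_a\nabla_a$, where $\nabla_a$
 acts on the coefficients in $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
The space $\cM_r$ is $K\otimes\Omega_{K_r/K_{r-1}}$, where $\Omega$ denotes
K\"ahler differentials. Hence $\dim\cM_r=d_r-d_{r-1}$. The module $\cM$ has
the same rank as $E$ over $K[k]/(q)$, and the Hilbert function of this ring
is $2r^{n-2}/(n-2)!+O(r^{n-3})$. This gives~(i).

If $E=S$, then $\fa=0$ because $Y^*$ is torsion-free. Then $d_r=\dim\cO_r$
for all $r$, so $\p=0$.

For (iii), let $f\in\p\cap\cO_r$ and $w=(w_0,\dots,w_r)$. The element
\[
 \sum_a\nabla_a\nabla_af
 =f'\Bigl(\sum_a\nabla_a\nabla_aw\Bigr)+\sum_af''(\nabla_aw,\nabla_aw)
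\]
lies in $\p$. By Fact~2 the first term on the right is in $\cO_r$. The
second is in $\cO_{r+1}$ and has symbol $2\sum k_a\nabla_as_r(f)$.
\end{proof}

\begin{lemma}\label{lem:killing}
If $E\ne0$, there is $d\in\cO\setminus\p$ such that no member of $\cC$ on
which $d\not\equiv0$ has a non-zero local Killing field.
\end{lemma}

\begin{proof}
At each frame, a Killing field $X$ gives a solution $(X,A)$ of the linear
equations $\nabla_Xf+\rho(A)f=0$, $f\in\cO$. Consider a solution over $K$
and clear denominators. For $r$ large and $f\in Y_r^*$, taking symbols gives
$(k\cdot X)f\in\fa$. As $E\ne0$, this forces $X=0$. So the components of $X$
are $K$-linear combinations of finitely many of the equations. Let $d$ be a
common denominator of the coefficients. Killing fields then vanish wherever
$d\ne0$, hence everywhere.
\end{proof}

\section{Linearisation}\label{sec:lin}

We keep the irreducible class $\cC$. In this section we vary the metric
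inside $\cC$ and differentiate Proposition~\ref{prop:pol}(iii). To have
commuting derivatives we work in coordinates.

\subsection{The Generic Coframe}

Let $\mathcal A_j$ be the ring generated by $1/\det e$ and the derivatives
of the $e^a_i$ of order at most $j$. Let $\mathcal A=\bigcup\mathcal A_j$,
and let $\mathfrak P\subset\mathcal A$ be the ideal of $\cC$, as in
Lemma~\ref{lem:noether}. By Fact~3,
\begin{equation}\label{eq:product}
 \mathcal A_j/(\mathfrak P\cap\mathcal A_j)
 =\bigl(\cO_{j-2}/(\p\cap\cO_{j-2})\bigr)\otimes\mathcal G_j,
\end{equation}
where $\mathcal G_j$ is a localised polynomial ring that records the choice
of chart and coframe. So the fraction field of $\mathcal A/\mathfrak P$ is
purely transcendental over $K$, and is formally real. Let $\bK$ be a real
closure of it, and $\bC=\bK(\sqrt{-1})$.

The derivations $\partial_i$ extend uniquely to $\bC$, and the formulae of
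local Riemannian geometry hold for the coframe $e$ over $\bK$. Write $D_a$
for the dual frame and $\omega$ for the Levi-Civita connection form. Then
$\nabla_at=D_at+\omega_a\cdot t$ for a tensor $t$, and
$\nabla_af=D_af+\rho(\omega_a)f$ for $f\in K$.

Let $\delta\colon\bC\to\Omega=\Omega_{\bC/\C}$ be the universal derivation.
We think of $\delta f$ as the first variation of $f$ inside the class. The
$\partial_i$ act on $\Omega$ and commute with $\delta$. So $\Omega$ is a
module over the ring $\mathcal D=\bC[\partial_1,\dots,\partial_n]$ of
differential operators. Define $\varepsilon$ by
$\delta e^a=\sum\varepsilon^a_be^b$. Then
\[
 \delta(D_af)=D_a\delta f-\sum_b\varepsilon^b_aD_bf .
\]

Let $F_j\subset\Omega$ be the $\bC$-span of $\delta\mathcal A_j$, with
$F_j=0$ for $j<0$. The associated graded space $\gr\Omega$ is a module over
$\gr\mathcal D=\bC[k]$, where $k_a$ is the symbol of $D_a$. It is generated
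by the $\varepsilon^a_b$. Suppose $\varepsilon=h+a$, with $h$ symmetric and
$a$ skew. The structure equations show that the leading terms of
$\delta\omega_X\in F_1$ and $\delta R\in F_2$ are
\begin{equation}\label{eq:leading}
 k\wedge hX-(k\cdot X)a\qquad\text{and}\qquad R_{k,h}.
\end{equation}
Write $\bC(k)$ for the function field of the null cone.

\begin{lemma}\label{lem:gr}
\begin{enumerate}[\upshape(i)]
\item The map $\delta$ embeds $\bC\otimes\cM$ in $\gr\Omega$ as a
 $\bC[k]$-submodule, raising degrees by two.
\item For each rational section $h$ of $E$ there is a $\bC[k]$-linear map
 $\chi_h\colon\gr\Omega\to\bC(k)$ with $\chi_h(\varepsilon)=h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $F_j/F_{j-1}$ is the space of differentials of the $j$-jets of the
class relative to the $(j-1)$-jets. By~\eqref{eq:product} it has
$\bC\otimes\cM_{j-2}$ as a direct summand, which gives~(i).

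Its dual consists of the changes in the $j$th derivatives of $e$ that are
tangent to the class. By~\eqref{eq:leading}, the change $k^j\otimes h$
alters $\nabla^{j-2}R$ by the plane wave $k^{j-2}\otimes R_{k,h}$, and fixes
the lower derivatives. It is tangent to the class because $h$ is annihilated
by $\fa$. This gives~(ii).
\end{proof}

\subsection{Order along the Null Cone}

We need a notion of order that ignores what happens on proper subvarieties
of $Q$. Let $\Sigma$ be the multiplicative set of homogeneous elements of
$\bC[k]$ not divisible by $q$. Put $\cL=\Sigma^{-1}\gr\Omega$. The maps
$\chi_h$ extend to $\cL$. Call $P\in\mathcal D$ \emph{admissible} if its
principal symbol $\sigma(P)$ is in $\Sigma$.

\begin{definition}
An element $\eta\in\Omega$ has \emph{order at most $j$}, written
$\eta\in\Omega_j$, if $P\eta\in F_{j+p}$ for some admissible $P$ of order
$p$. In this case we put $\sigma_j(\eta)=[P\eta]/\sigma(P)\in\cL$, where
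$[P\eta]$ is the class in $F_{j+p}/F_{j+p-1}$.
\end{definition}

\begin{lemma}
The set $\Omega_j$ is a $\bC$-subspace containing $F_j$. The map $\sigma_j$
is well defined and linear, with kernel $\Omega_{j-1}$. If $D\in\mathcal D$
has order $d$, then $D\Omega_j\subset\Omega_{j+d}$ and
$\sigma_{j+d}(D\eta)=\sigma(D)\sigma_j(\eta)$.
\end{lemma}

\begin{proof}
Suppose $P\eta\in F_{j+p}$ and $\eta\in F_s$. In the identity
\[
 P^\nu D=\sum_{t=0}^\nu\binom\nu t(\operatorname{ad}P)^t(D)\,P^{\nu-t},
\]
the operator $(\operatorname{ad}P)^t(D)$ has order at most $d+t(p-1)$. So
for $\nu>\max(s-j,0)$ we get
\[
 P^\nu D\eta\equiv DP^\nu\eta\pmod{F_{j+d+\nu p-1}},
 \qquad DP^\nu\eta\in F_{j+d+\nu p}.
\]
This proves the statements about $D$. Now take $D=P'$, an admissible
operator that serves for another element $\eta'\in\Omega_j$. Then $P^\nu P'$
serves for both $\eta$ and $\eta'$, and gives the same symbols as $P$ and
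$P'$ do. Hence $\Omega_j$ is a subspace, and $\sigma_j$ is well defined and
linear. Finally, $\sigma_j(\eta)=0$ means that an element of $\Sigma$ kills
$[P\eta]$, that is, $\eta\in\Omega_{j-1}$.
\end{proof}

Put
\[
 \bC_0=\{c\in\bC:\delta c\in\Omega_0\},\qquad \bK_0=\bC_0\cap\bK .
\]
The set $\bC_0$ is an algebraically closed subfield containing the $e^a_i$,
so $\bK_0$ is real closed.

We may rotate the coframe by any element of $\Or(n,\bK_0)$. The new
$\varepsilon$ has order at most $0$, and $\chi_h\sigma_0(\varepsilon)=h+a$
with $a$ skew. So~\eqref{eq:leading} gives the following in any such
coframe. If $h=u\otimes u$ is a section of $E$, and $t$ is a tensor with
components in $\bC_0$, then
\begin{equation}\label{eq:nabla}
 \chi_h\sigma_1(\delta\nabla t)=k\otimes t'+u\otimes(k\wedge u)\cdot t
\end{equation}
for some tensor $t'$.

\subsection{The Closure Condition}

The Lie algebra $\so(V_\C)$ acts on the bundle $S$. For a subbundle $E$
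defined near $\ell\in Q$, let
$(A\cdot E)_\ell\in\operatorname{Hom}(E_\ell,S_\ell/E_\ell)$ be the
derivative of $\exp(tA)E$ at $\ell$, taken at $t=0$.

\begin{definition}
A rational subbundle $E\subset S$ is \emph{closed} if it is defined on a
non-empty Zariski open set $Q^\circ\subset Q$ on which
\begin{equation}\label{eq:closed}
 \bigl((k\wedge h\ell)\cdot E\bigr)_\ell=0
 \quad\text{for all }k,\ell\in Q^\circ
 \text{ with }k\cdot\ell=0\text{ and all }h\in E_k .
\end{equation}
\end{definition}

\begin{proposition}\label{prop:closed}
The polarisation $E$ of an irreducible class is closed. For all constant
null vectors $\ell\in\C^n$ outside a proper subvariety, the space $E_\ell$
is defined over $\bC_0$.
\end{proposition}

\begin{proof}
Regard $E_\ell$ as a subspace of $\bC\otimes Y_0$ by means of
$h\mapsto R_{\ell,h}$. Let $y=y(\ell)$ be its coordinates in an affine chart
of the Grassmannian. These are rational functions of the null vector $\ell$,
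with coefficients in $K$. An element $A\in\so(n)$ acts by
$A\cdot y=\beta_A(y)-\partial_{A\ell}y$, where $\beta_A$ is a polynomial
vector field on the chart. The value $(A\cdot y)(\ell)$ represents
$(A\cdot E)_\ell$.

By Proposition~\ref{prop:pol}(iii) we have $\sum\ell_a\nabla_ay=0$. By
equivariance this reads
\begin{equation}\label{eq:transport}
 D_\ell y+\omega_\ell\cdot y=0 .
\end{equation}
Apply $\delta$, treating $\ell$ as constant, and suppose that
$\delta y\in\bC(\ell)\otimes\Omega_j$ with $j\geqslant0$. Differentiation in
$\ell$ preserves this space. Hence
\[
 D_\ell\,\delta y+(\delta\omega_\ell)\cdot y\in\bC(\ell)\otimes\Omega_j .
\]
If $j>0$, this gives $(k\cdot\ell)\sigma_j(\delta y)=0$. For each particular
$\ell\ne0$ the linear form $k\cdot\ell$ is in $\Sigma$, so it is invertible
on $\cL$. Thus $\sigma_j(\delta y)=0$ and we may lower $j$. We conclude that
$\delta y$ has order at most $0$, which is the second assertion.

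For $j=0$ we obtain
$(k\cdot\ell)\sigma_0(\delta y)+\sigma_1(\delta\omega_\ell)\cdot y=0$. Apply
$\chi_h$, with $h$ running through a rational frame of $E$. By
\eqref{eq:leading},
\[
 (k\cdot\ell)\,z+(k\wedge h\ell)\cdot y=0,\qquad
 z\in\bC(\ell)\otimes_\bC\bC(k).
\]
Here $z$ is a finite sum of products of a function of $\ell$ and a function
of $k$. It is therefore regular on some $Q^\circ\times Q^\circ$, and we may
set $k\cdot\ell=0$.
\end{proof}

\section{Closed Polarisations and Holonomy Algebras}\label{sec:alg}

This section is purely algebraic. We work over $\C$ and write $V$ for
$V_\C$.

Let $G$ be one of the groups in Table~\ref{tab}. For generic null $k$ put
\[
 P^G_k=\{u:k\wedge u\in\g_\C\}/\C k\subset N_k .
\]
For $\Un(m)$ this is the line spanned by $Jk$. For $G_2$ and $\Spin(7)$ it
is an isotropic space of dimension $2$ or $3$. In these two cases $G_\C$ is
transitive on $Q$, and the stabiliser of the line $\C k$ acts irreducibly on
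$P_k^G$, through $\mathrm{GL}(2)$ or $\mathrm{GL}(3)$. In all cases the
elements $k\wedge u$ with $u\in P_k^G$ span $\g'_\C$, where $\g'=[\g,\g]$.

\begin{table}[ht]
\begin{tabular}{@{}cccc@{}}
\toprule
$G$&$n$&$\dim P_k^G$&$2\dim S^2P^G_k$\\
\midrule
$\Un(m)$&$2m\geqslant6$&$1$&$2$\\
$G_2$&$7$&$2$&$6$\\
$\Spin(7)$&$8$&$3$&$12$\\
\bottomrule
\end{tabular}
\medskip
\caption{The closed polarisations for $n\geqslant5$. The last column is the
number of functions of $n-1$ variables given by
Proposition~\ref{prop:pol}(i).}\label{tab}
\end{table}

\begin{theorem}\label{thm:alg}
Let $E\subset S$ be a closed rational subbundle, defined over $\R$, with
$0\ne E\ne S$.
\begin{enumerate}[\upshape(a)]
\item If $n=4$, then $E_k$ is spanned by $u\otimes u$, where $k\wedge u$ is
 self-dual for all $k$, or anti-self-dual for all $k$.
\item If $n\geqslant5$, then $E=S^2P^G$ for a subgroup $G$ conjugate in
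 $\Or(n)$ to one in Table~\ref{tab}.
\end{enumerate}
\end{theorem}

Once the degrees of the polynomials defining $E$ and $Q^\circ$ are bounded,
this is a first-order statement about $\R$. By the Tarski--Seidenberg
principle~\cite{BCR}, it then holds over every real closed field.

\subsection{Restriction to a Line}

\begin{lemma}\label{lem:line}
Let $\ell\in Q^\circ$, and let $k\in\ell^\perp$ be null, with $h(k,k)\ne0$
for some $h\in E_\ell$. Let $L$ be the span of $k$ and $\ell$.
\begin{enumerate}[\upshape(i)]
\item There is a subalgebra $\mathfrak l\subset\so(V)$ that preserves $L$,
 maps isomorphically to $\mathfrak{sl}(L)$, and preserves the restriction of
 $E$ to $\mathbb P(L)\cap Q^\circ$.
\item The element $H\in\mathfrak l$ with $Hk=k$ and $H\ell=-\ell$ acts on
 $N_\ell$ as $k'\wedge k$, where $k'$ is null and $k\cdot k'=1$.
\item For all $h\in E_\ell$, the element $k\wedge hk\in\so(N_\ell)$
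 preserves $E_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak s$ be the Lie algebra of those $A\in L\wedge V$ that are
trace-free on $L$ and satisfy $(A\cdot E)_y=0$ for all
$y\in\mathbb P(L)\cap Q^\circ$. An element of $\mathfrak s$ that preserves
the line $\C\ell$ preserves $E_\ell$.

Let $x,y$ be a basis of $L$, with $x\in Q^\circ$, and let $h\in E_x$. Up to
scale, $A=x\wedge hy$ does not depend on $y$. So~\eqref{eq:closed} shows
that $A\in\mathfrak s$. We have $Ax=0$ and $Ay=-h(y,y)x$. By hypothesis we
can make $h(y,y)\ne0$ for every $x$ near $\ell$. Hence $\mathfrak s$ maps
onto $\mathfrak{sl}(L)$. The kernel lies in the nilpotent algebra
$L\wedge L^\perp$, and a Levi subalgebra $\mathfrak l$ satisfies~(i).

The algebra $\mathfrak l$ acts trivially on $L^\perp/L$. Its fixed space
$V_0\subset L^\perp$ is therefore non-degenerate, of dimension $n-4$, and
$V_0^\perp$ is a sum of two $2$-dimensional modules. Thus
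$N_\ell=\C k\oplus V_0\oplus\C k'$, with $k'\in V_0^\perp$, and $H$ has
weights $1,0,-1$ on the summands. This is~(ii).

For $h\in E_\ell$ write $hk=\alpha k'+\beta k+v$ in $N_\ell$, with
$v\in V_0$. We know that $\ell\wedge hk\in\mathfrak s$. The
$\mathfrak l$-module $L\wedge V_0$ is a sum of $2$-dimensional modules,
while $\Lambda^2V_0^\perp$ contains none. Hence $\ell\wedge v\in\mathfrak s$.
Acting by $\mathfrak l$ gives $k\wedge v\in\mathfrak s$. So both $k\wedge v$
and $k\wedge k'$ preserve $E_\ell$, which gives~(iii).
\end{proof}

If $n=4$, then $S_\ell$ is spanned by $k\otimes k$ and $k'\otimes k'$, on
which $H$ has different weights. So $E_\ell$ is one of these two lines, and
Theorem~\ref{thm:alg}(a) follows. From now on $n\geqslant5$. The null cone
of $N_\ell$ is then irreducible, so Lemma~\ref{lem:line}(iii) holds for
every null $k\in N_\ell$, by density.

\begin{lemma}
For $\ell\in Q^\circ$ we have $E_\ell=S^2P_\ell$, where
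$P_\ell\subset N_\ell$ is isotropic.
\end{lemma}

\begin{proof}
We drop the subscript $\ell$. Let $\mathfrak b\subset\so(N)$ be the
stabiliser of $E$. It is proper, since $S^2_0N$ is irreducible. Suppose
$z\in\so(N)$ is orthogonal to $k\wedge hk$ for all null $k$. Then the
trace-free symmetric endomorphism $[h,z]$ vanishes, as a quadratic form, on
the null cone. So $[h,z]=0$.

In particular $\mathfrak b^\perp$ commutes with $E$, and
$0\ne\mathfrak b^\perp\subset\mathfrak b$. If $\mathfrak b$ were irreducible
on $N$, it would be semisimple, with non-degenerate trace form. So
$\mathfrak b$ is reducible. Let $P_0$ be a minimal non-zero invariant
subspace.

Take $0\ne h\in E$ and a generic null $k$. Then $k\wedge hk$ is a non-zero
multiple of $k\wedge k''$, where $k''$ is null and $k\cdot k''=1$. Its
spectral projections $v\mapsto(k\cdot v)k''$ and $v\mapsto(k''\cdot v)k$
preserve $P_0$. As $k$ lies in neither $P_0^\perp$ nor $P_0$, we get
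$k''\in P_0\cap P_0^\perp$. By minimality $P_0$ is isotropic. Moreover
$k\wedge hk\in N\wedge P_0$ for all null $k$.

By the first paragraph, $h$ commutes with $\Lambda^2P_0^\perp$. This says
that $x\odot hy=y\odot hx$ for $x,y\in P_0^\perp$. Since
$\dim P_0^\perp\geqslant2$, it follows that $h$ is a scalar $c$ on
$P_0^\perp$. Then $h-c\in S^2P_0$ is nilpotent, and taking the trace gives
$c=0$. Thus $E\subset S^2P_0$.

For $h,h'\in E$ and null $k$ we now have
$(k\wedge hk)\cdot h'=hk\odot h'k\in E$. Let
$P=\{u\in P_0:u\otimes u\in E\}$. This set contains every $hk$. Taking
$h=u\otimes u$ and $h'=u'\otimes u'$ shows that $u\odot u'\in E$ for
$u,u'\in P$. Hence $P$ is a subspace and $E=S^2P$.
\end{proof}

\subsection{The Symmetry Algebra}

Let $\mathfrak n\subset\so(n)$ be the Lie algebra of the stabiliser of $E$.
As $E$ is real, $\mathfrak n_\C$ is its stabiliser in $\so(V)$.

\begin{lemma}\label{lem:sym}
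For generic null $k$ and all $u\in P_k$ we have
$k\wedge u\in\mathfrak n_\C$.
\end{lemma}

\begin{proof}
Let $p=\dim P_\ell$, and let $\hat P_\ell\subset\ell^\perp$ be the preimage
of $P_\ell$. The coordinate ring of $Q$ is factorial. So the line
$\Lambda^{p+1}\hat P_\ell$ is spanned by $\Phi(\ell)$, where $\Phi$ is a
homogeneous polynomial map whose zero set $Z\subset Q$ has codimension at
least two.

We first find the degree of $\Phi$. By Kleiman's transversality
theorem~\cite{Kleiman}, a generic line $\mathbb P(L)\subset Q$ misses $Z$.
Lemma~\ref{lem:line} applies to such a line, and $\Phi|_L$ is
$\mathfrak l$-equivariant. The space $P_\ell$ is $H$-invariant and is not
orthogonal to $k$, so it contains $k'$. Being isotropic, it does not contain
$k$. Hence $H$ has weight $-2$ on $\Lambda^{p+1}\hat P_\ell$. It has weight
$-1$ on $\ell$, so $\Phi$ has degree two.

Now let $k$ be generic, $0\ne u\in P_k$ and $A=k\wedge u$. The variety
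$Q_k=Q\cap k^\perp$ is irreducible and normal. By Kleiman's theorem it meets
$Q^\circ$, and meets $Z$ in codimension at least two. Apply
\eqref{eq:closed} to $h=u\otimes u$, for which
$k\wedge h\ell=(u\cdot\ell)A$. We find that $A\cdot\Phi=c\,\Phi$ on $Q_k$,
where the function $c$ is regular away from $Z$, and is therefore constant.
Since $A$ is nilpotent and preserves $Q_k$, we have $c=0$.

Thus $A\cdot\Phi=(k\cdot\ell)\Phi'$ on $Q$, with $\Phi'$ linear in $\ell$.
Like $\Phi$, the map $\Phi'$ takes values in
$\ell\wedge\Lambda^p\ell^\perp$, so it is a global section of $\Lambda^pN$.
For $0<p<n-2$ the highest weights of this homogeneous bundle have first
entry $0$ and second entry $1$. They are not dominant, and $\Phi'=0$ by the
Borel--Weil theorem. Hence $A\cdot\Phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}\textup{(b)}]
Let $k=x+\sqrt{-1}\,y$ be generic, with $x,y$ real and orthonormal.
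Represent a non-zero element of $P_k$ by a vector $u$ orthogonal to
$\bar k$. Then $\mathfrak n_\C$ contains
\[
 [k\wedge u,\bar k\wedge\bar u]
 =(k\cdot\bar k)\,u\wedge\bar u+(u\cdot\bar u)\,k\wedge\bar k ,
\]
which sends $x$ to a non-zero multiple of $y$. Varying $y$ shows that the
compact connected group with Lie algebra $\mathfrak n$ has an open orbit on
the unit sphere. So it acts transitively. By the classification of
Montgomery--Samelson and Borel~\cite[7.13]{Besse}, it is $\SO(n)$, $\Un(m)$,
$\SU(m)$, $G_2$, $\Spin(7)$, $\Spin(9)$, or a subgroup of $\Sp(m)\Sp(1)$
with $m\geqslant2$.

The group $\SO(n)$ is excluded because $0\ne E\ne S$. The element
$k\wedge u$ has rank two and square zero. Non-zero nilpotent elements of
$\mathfrak{spin}(9)_\C$ have rank at least four on $\C^{16}$, which excludes
$\Spin(9)$. An element of $\mathfrak{sp}(m)_\C+\mathfrak{sp}(1)_\C$ with
square zero lies in one of the summands. If it has rank two on
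$\C^{2m}\otimes\C^2$, its image is $e\otimes\C^2$ for some $e$. But a
generic null vector is not decomposable, so this case is excluded too.

In the remaining cases $0\ne P_k\subset P_k^G$, with $G$ as in
Table~\ref{tab}. Equality holds for $\Un(m)$ by dimension, and for $G_2$ and
$\Spin(7)$ by irreducibility.
\end{proof}

\section{Intrinsic Torsion and Special Metrics}\label{sec:geo}

\begin{definition}
An Einstein manifold is \emph{special} if on some non-empty open subset one
of the following holds:
\begin{enumerate}[\upshape(a)]
\item the metric is K\"ahler;
\item $n=4$ and the metric is half conformally flat;
\item $n=6$ and the metric is nearly K\"ahler;
\item $n=7$ and the metric comes from a parallel or nearly parallel
 $G_2$-structure;
\item $n=8$ and the holonomy lies in $\Spin(7)$.
\end{enumerate}
\end{definition}

We will show that an irreducible class with $0\ne E\ne S$ has special
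members.

\subsection{Dimension at Least Five}

We follow the conventions of~\cite{CS}. A $G$-structure has a minimal
connection $\Nt=\nabla-\xi$, where $\xi\in V\otimes\gp$ is the intrinsic
torsion. The curvature $\tilde R\in\Lambda^2V\otimes\g$ of $\Nt$ satisfies
\begin{equation}\label{eq:curv}
 R=\tilde R+\alt\Nt\xi+(\xi^2),
\end{equation}
where $(\alt\Nt\xi)_{X,Y}=(\Nt_X\xi)_Y-(\Nt_Y\xi)_X$ and $(\xi^2)$ is
quadratic in $\xi$. A superscript $\perp$ denotes projection to $\gp$.

For $G$ in Table~\ref{tab}, let $W_1\cong V$ be the module of tensors
$X\mapsto(X\wedge\theta)^\perp$ with $\theta\in V$. Let $W_0$ be the real
forms of type $(3,0)+(0,3)$ for $\Un(m)$, the line of invariant three-forms
for $G_2$, and zero for $\Spin(7)$.

\begin{lemma}\label{lem:W}
Let $W\subset V\otimes\gp$ be the module of tensors $\xi$ with
$[\xi_\ell,\ell\wedge u]=0$ for generic null $\ell$ and all $u\in P^G_\ell$.
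Then $W\subset W_0\oplus W_1$.
\end{lemma}

\begin{proof}
For $\Un(m)$, write $\ell=z+w$ with $z\in V^{1,0}$, $w\in V^{0,1}$ and
$z\cdot w=0$. The endomorphism $\xi_\ell$ commutes with $z\wedge w$ and
anticommutes with $J$, so $\xi_\ell z\in\C w$. Hence $\xi_\ell z\cdot y=0$
for all $y\in V^{1,0}$ orthogonal to $w$. Rescaling $w$ gives
$\xi_zz\cdot y=0$ and $\xi_wz\cdot y=0$ separately. As $m\geqslant3$, the
first equation holds for all $z,y\in V^{1,0}$, so the $(3,0)$ part of $\xi$
is totally skew. The second says that the remaining part is pure trace.

For $G_2$ we have $\gp\cong V$, and $\xi$ corresponds to an endomorphism $B$
of $V$. The condition is $(\ell\wedge u)B\ell=0$, that is,
$B\ell\cdot\ell=0=B\ell\cdot u$. So the symmetric part of $B$ is scalar, and
its skew part is orthogonal to $\g$.

For $\Spin(7)$, the module $V\otimes\gp$ is the sum of $W_1$ and an
irreducible module of dimension $48$. We have $W_1\subset W$, because
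$[\ell\wedge\theta,\ell\wedge u]$ is a multiple of $\ell\wedge u\in\g_\C$.
Also $W\ne V\otimes\gp$, because $\g$ acts faithfully on $\gp$.
\end{proof}

The next proof uses only linear algebra, the first Bianchi identity and
$d^2=0$. It is therefore valid over $\bK$.

\begin{lemma}\label{lem:lee}
Suppose an Einstein metric has a $G$-structure with $\xi\in W_0\oplus W_1$,
and let $\theta$ be the component in $W_1$. Put $\zeta=J\theta$ if
$G=\Un(m)$, and $\zeta=\theta$ otherwise. Then the trace-free symmetric part
of $\Nt\zeta$ is a universal quadratic expression in $\xi$.
\end{lemma}

\begin{proof}
Let $U$ be the space of $J$-anti-invariant symmetric tensors for $\Un(m)$,
and $U=S^2_0V$ otherwise. This is an irreducible $G$-module. It occurs
exactly once in $V\otimes(W_0\oplus W_1)$, namely in $V\otimes W_1$.

By~\eqref{eq:curv}, the Bianchi identity and the equation $\Ric_0=0$ form a
linear system for $(\tilde R,\Nt\xi)$, with right-hand side quadratic in
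$\xi$. We claim that the $U$-component of $\Nt\xi$ vanishes for every
solution of the homogeneous system. If not, then by equivariance there is a
solution whose second entry is some $B\in U$ with $B\ne0$. Now
$\alt B=R_B^\perp$, where $R_B(X,Y)=Y\wedge BX-X\wedge BY$ is an algebraic
curvature tensor with Ricci tensor $\pm(n-2)B$. So $\tilde R+\alt B-R_B$ is
an algebraic curvature tensor with values in $\g$. Its Ricci tensor is
$J$-invariant for $\Un(m)$, and zero otherwise. This contradicts $\Ric_0=0$.
Thus the $U$-component of $\Nt\theta$ is quadratic in $\xi$, which settles
$G_2$ and $\Spin(7)$.

For $\Un(m)$, the K\"ahler form $\kappa$ satisfies
$d\kappa=\psi+c\,\theta\wedge\kappa$, where $c\neq0$ and $\psi$ has type
$(3,0)+(0,3)$~\cite{GH}. Wedging with $\kappa$ is injective on two-forms. So
the $(2,2)$ part of $d^2\kappa=0$ shows that the $J$-invariant skew part of
$\Nt\theta$ is quadratic in $\xi$. This part and the $U$-component together
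determine the symmetric part of $\Nt(J\theta)$.
\end{proof}

\begin{proposition}\label{prop:five}
Let $n\geqslant5$, and let $\cC$ be an irreducible class with $0\ne E\ne S$.
Then there is $d\in\cO\setminus\p$ such that every member of $\cC$ on which
$d\not\equiv0$ is special.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:closed} and Theorem~\ref{thm:alg}, the bundle $E$
is conjugate over $\bK$ to some $S^2P^G$. Let $\Pi$ be the orthogonal
projection of $\Lambda^2V$ onto the span of the values of all $R_{k,h}$ with
$h\in E_k$. It is an equivariant tensor with components in $K$, and it is
conjugate to the projection $\Pi_0$ onto $\g'$. The span is already obtained
from finitely many constant null vectors $k$. So $\Pi$ has components in
$\bK_0$, by Proposition~\ref{prop:closed}.

As $\bK_0$ is real closed, we may rotate the coframe by an element of
$\Or(n,\bK_0)$ so that $\Pi=\Pi_0$. Then $E=S^2P^G$ has constant
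coefficients. Put $\xi=\omega^\perp$.

\emph{The torsion lies in $W$.} Equation~\eqref{eq:transport} now says that
$(\xi_\ell\cdot E)_\ell=0$. By the definition of $P^G$, this gives
$[\xi_\ell,\ell\wedge u]\in\g_\bC$ for $u\in P^G_\ell$. The bracket also
lies in $\gp_\bC$, so it vanishes.

\emph{The torsion has components in $\bK_0$.} We know that
$\delta\xi\in\Omega_1$. For $h\in E_k$ the tensor $R_{k,h}$ has values in
$\g_\bC$. So the components of $R^\perp$ define torsion elements of
$\bC\otimes\cM$, and $\sigma_2(\delta R^\perp)=0$ in $\cL$. Since
$R=d\omega+\omega\wedge\omega$, this means that
\[
 (k\cdot X)\,\sigma_1(\delta\xi_Y)=(k\cdot Y)\,\sigma_1(\delta\xi_X).
\]
Linear forms are invertible on $\cL$, so $\sigma_1(\delta\xi)=k\otimes a$
with $a\in\cL\otimes\gp$. This tensor lies in $\cL\otimes W$. Hence
$[a,\ell\wedge u]=0$ for generic constant $\ell$ and all $u\in P_\ell^G$.
The algebra $\g'$ fixes no non-zero element of $\gp$, so $a=0$ and
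$\delta\xi\in\Omega_0$. In particular~\eqref{eq:nabla} also holds with $\Nt$
in place of $\nabla$.

\emph{The component $\theta$ vanishes.} By Lemmas~\ref{lem:W}
and~\ref{lem:lee}, the trace-free symmetric part of $\Nt\zeta$ has
components in $\bK_0$. Let $u$ be a non-zero rational section of $P^G$.
By~\eqref{eq:nabla}, the symmetric part of
\[
 k\otimes t'+u\otimes\bigl((k\cdot\zeta)u-(u\cdot\zeta)k\bigr)
\]
is a multiple of the metric. It has rank at most three, so it is zero.
Reducing modulo $k$ gives $k\cdot\zeta=0$ in $\bC(k)$, whence $\zeta=0$.

\emph{The component in $W_0$.} We now have $\xi\in W_0$. Suppose
$G=\Un(m)$. Then $\Nt\xi=0$. This is Kirichenko's theorem for nearly
K\"ahler manifolds, and the following proof from~\cite[\S6]{CS} works
over~$\bK$. The tensor $\alt\Nt\xi$ is orthogonal to $\tilde R$, as it has
values in $\gp$. It is orthogonal to $R$, as $\Nt\xi\in V\otimes\Lambda^3V$.
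It is orthogonal to $(\xi^2)$, as the centre of $\Un(m)$ has weights
$\pm2,\pm4$ on $V\otimes W_0$ and $0,\pm6$ on $S^2W_0$. So it vanishes
by~\eqref{eq:curv}, and $\alt$ is injective on $V\otimes\Lambda^3V$.

Now~\eqref{eq:nabla} with $t=\xi$ gives $(k\wedge u)\cdot\xi=0$. So $\xi$ is
invariant under $\mathfrak{su}(m)$, and it vanishes unless $m=3$.

\emph{Return to the members of $\cC$.} Let $W_*=W_0$ if $n$ is $6$ or $7$,
and $W_*=0$ otherwise. We have shown that $(\Pi,\nabla\Pi)$ is a $\bK$-point
of
\[
 \Or(n)\cdot\{(\Pi_0,\xi\cdot\Pi_0):\xi\in W_*\}.
\]
This is a homogeneous vector bundle over a compact orbit, and so is a real
algebraic set. Its equations therefore hold for $(\Pi,\nabla\Pi)$ in $K$.
Let $d$ be a common denominator for the components of $\Pi$ and
$\nabla\Pi$. On a member of $\cC$, near a frame where $d\ne0$, the tensor
$\Pi$ defines a $G$-structure, because the stabiliser of $\Pi_0$ has Lie
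algebra $\g$. Its intrinsic torsion is in $W_*$, so the metric is special.
\end{proof}

\subsection{Dimension Four}

Here $E$ determines only an orientation, and we need the finer structure of
$\fa$. Write $V_\C=\Delta_+\otimes\Delta_-$ and $k=s\otimes t$. Then
$Q=\mathbb P^1\times\mathbb P^1$. The space $Y_r^*$ is the sum of the spaces
$Y_r^+$ and $Y_r^-$ of polynomials in $(s,t)$ of bidegrees $(r+4,r)$ and
$(r,r+4)$. The self-dual Weyl tensor $\Psi$ corresponds to $Y_0^+$.

\begin{proposition}\label{prop:four}
Proposition~\ref{prop:five} also holds for $n=4$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:alg}(a), after reversing orientations if necessary, we
may assume that $E_k$ is spanned by $h=u\otimes u$ with $u=s'\otimes t$. The
element $k\wedge u$ is then a multiple of
$t^2\in S^2\Delta_-=\mathfrak{sl}(\Delta_-)$. Also
$0\ne\fa\subset K\otimes Y^+$.

Let $f\in K(\sqrt{-1})[s,t]$ be the product of the distinct irreducible
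common factors of the elements of $\fa$, scaled so that one coefficient
is~$1$.

\emph{Case 1: $f$ is not constant.} By Proposition~\ref{prop:pol}(iii), each
factor of $f$ divides its own image under $\sum k_a\nabla_a$. So
\begin{equation}\label{eq:f}
 (D_\ell f+\omega_\ell\cdot f)(\ell)\equiv0\pmod f .
\end{equation}
We argue as in Proposition~\ref{prop:closed}. Suppose that $\delta f$ has
order at most $j$, where $j>0$. Apply $\delta$ to~\eqref{eq:f} and evaluate
at a zero $\ell$ of $f$. This gives $(k\cdot\ell)\sigma_j(\delta f)(\ell)=0$.
So $\sigma_j(\delta f)$ is a multiple of $f$, and it vanishes by the
normalisation. Hence $\delta f$ has order at most $0$.

Applying $\chi_h\sigma_1$, we get $((k\wedge h\ell)\cdot f)(\ell)=0$
whenever $k$ is generic, $f(\ell)=0$ and $k\cdot\ell=0$. Take $k=s\otimes t$
and $\ell=s\otimes t'$, where $t'$ is a root of $f(s,\cdot)$. Then
$u\cdot\ell\ne0$, and the equation says that the root $t'$ is multiple. This
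is impossible for generic $s$, as $f$ is square-free. So $f$ depends on $s$
alone.

Consider a member of $\cC$, near a frame where the denominators and the
discriminant of $f$ are non-zero. A root $s$ of $f$ defines a distribution
$s\otimes\Delta_-$, which is $T^{0,1}$ for an orthogonal almost complex
structure with self-dual K\"ahler form. Equation~\eqref{eq:f} says that
$\nabla_\ell s$ is proportional to $s$ for $\ell\in T^{0,1}$. So the
structure is integrable. By the Riemannian Goldberg--Sachs
theorem~\cite{AG}, the tensor $\Psi$ has a repeated eigenvalue.

If $\Psi\equiv0$ we are done. Otherwise we use a theorem of
Derdzi\'nski~\cite{Derdzinski}: where $\Psi\ne0$, the metric $|\Psi|^{2/3}g$
is K\"ahler for some $J$, and $J\operatorname{grad}|\Psi|^{-1/3}$ is a
Killing field of $g$. Multiplying $d$ by the element of
Lemma~\ref{lem:killing}, we may assume that this field is zero. Then $g$ is
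K\"ahler.

\emph{Case 2: $f=1$.} We have $\bC\otimes\cM=T\oplus(\bC\otimes Y^-)$, where
the torsion module $T=\bC\otimes((K\otimes Y^+)/\fa)$ has finite support in
$Q$. We claim that
\begin{equation}\label{eq:claim}
 c\in\cO,\quad\delta c\in\Omega_1\quad\Longrightarrow\quad
 \delta c\in\Omega_0 .
\end{equation}

Let $\Omega'$ be the $\bC$-span of $\delta\cO$. From
$\nabla_ac=D_ac+\rho(\omega_a)c$ we get $D_a\Omega'\subset\Omega'+F_1$. So
an operator of order $p$ maps $\Omega'$ into $\Omega'+F_p$. By
Lemma~\ref{lem:gr}(i), the class in $F_i/F_{i-1}$ of an element of
$\Omega'\cap F_i$ lies in $\bC\otimes\cM$.

Let $P$ be any admissible operator, of order $p$, whose symbol annihilates
$T$. Let $j\geqslant1$ be minimal such that $P^\nu\delta c\in F_{j+\nu p}$
for some $\nu$. By the previous paragraph the class of $P^\nu\delta c$ lies
in $\bC\otimes\cM$. If $j>1$, then $\sigma_j(\delta c)=0$, so this class
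lies in $T$. It is then killed by $\sigma(P)$, which contradicts minimality.
Hence $j=1$, and $\sigma_1(\delta c)$ belongs to
$\sigma(P)^{-\nu}(\bC\otimes Y^-)$.

Thus $\sigma_1(\delta c)$ is a rational function of bidegree $(-1,3)$, with
poles only along $\sigma(P)=0$. The possible symbols $\sigma(P)$ have only
finitely many common zeros on $Q$. So the function is a polynomial of
negative degree in $s$, and is zero. This proves~\eqref{eq:claim}.

The leading term of $\delta\Psi\in F_2$ lies in $T$, so
$\delta\Psi\in\Omega_1$. By~\eqref{eq:claim}, the components of $\Psi$ are
in $\bC_0$. Then $\delta\nabla\Psi\in\Omega_1$, so the components of
$\nabla\Psi$ are in $\bC_0$. In the same way, so are those of
$\nabla^2\Psi$. Formula~\eqref{eq:nabla}, applied to the tensor
$\nabla\Psi$, now gives $(k\wedge u)\cdot\nabla\Psi=0$. Hence $\nabla\Psi$
is invariant under $\mathfrak{sl}(\Delta_-)$. It lies in
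$\Delta_+\otimes\Delta_-\otimes S^4\Delta_+$, so $\nabla\Psi=0$ in $K$.

On each member of $\cC$, therefore, either $\Psi=0$, or $\Psi$ is parallel
and has a simple eigenvalue. In the second case the eigenform is locally a
K\"ahler form.
\end{proof}

\subsection{Classification}

\begin{theorem}\label{thm:main}
Let $\cC$ be a class of Einstein $n$-manifolds, $n\geqslant4$, that
satisfies a curvature identity. Then the members of $\cC$ that are not
special depend on functions of at most $n-2$ variables.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:noether}, the non-special members form a finite union of
irreducible classes $\cC_i$. Each satisfies a curvature identity, so its
polarisation is not $S$, by Proposition~\ref{prop:pol}(ii). If the
polarisation were non-zero, then $\cC_i$ would have a special member, by
Proposition~\ref{prop:five} or~\ref{prop:four}. So it is zero, and
$d_r(\cC_i)=O(r^{n-2})$ by Proposition~\ref{prop:pol}(i).
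\end{proof}

\begin{remark}
No entry can be dropped from the list. Each of the families (a)--(e)
satisfies a curvature identity, since either its curvature operator or its
Weyl operator has a kernel. As recalled in the introduction, each depends on
functions of $n-1$ variables when $\lambda$ has an appropriate sign.
Proposition~\ref{prop:pol} and Theorem~\ref{thm:alg} also show that, for an
irreducible class, the number of functions of $n-1$ variables can only be
$0$, $2$, $6$, $12$ or $n(n-3)$. The last value occurs only when the class
satisfies no identity.
\end{remark}

\section{Einstein Metrics from $G$-Structures}\label{sec:G}

Let $G\subset\Or(n)$ be any closed subgroup with $\g\ne\so(n)$, and let
$W\subset V\otimes\gp$ be any submodule. Write $\cC(G,W)$ for the class of
Einstein manifolds that have, on some open set, a $G$-structure with
intrinsic torsion in $W$. If the condition $\xi\in W$ implies the Einstein
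equations, then this class contains all its solutions with Einstein constant
$\lambda$.

For a fixed metric, $\xi\in W$ is a first-order equation for the
$G$-structure. Its characteristic cone is
\[
 \Xi=\{k\in V_\C:k\otimes a\in W_\C\text{ for some }0\ne a\in\gp_\C\}.
\]
We assume that $\Xi$ has codimension at least three. For null $k$ let $E'_k$
be the space of $h\in S_k$ for which $X\mapsto(k\wedge hX)^\perp$ lies in
$W_\C+k\otimes\gp_\C$.

\begin{lemma}\label{lem:proper}
For generic null $k$ we have $E'_k\ne S_k$.
\end{lemma}

\begin{proof}
Suppose not. Then for each null $k\notin\Xi$ and each trace-free
$h\in S^2(k^\perp)$, there is a unique $a(k,h)\in\gp_\C$ such that
$X\mapsto(k\wedge hX)^\perp+(k\cdot X)a(k,h)$ lies in $W_\C$. Let
$\mathcal B$ be the bundle over $Q$ whose fibre is the space of such $h$.
The components of $a$ are sections of $\mathcal B^*$ away from a set of
codimension at least two, so they extend to $Q$. There is an exact sequence
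\[
 0\to(V\otimes\cO_Q(-1))\oplus\cO_Q\to S^2V\otimes\cO_Q\to\mathcal B^*\to0,
\]
and $H^1(Q,\cO_Q(j))=0$ for all $j$. Hence $a(k,h)=\alpha(h)$, where the
linear map $\alpha$ does not depend on $k$.

Let $k,v\notin\Xi$ be orthogonal null vectors, and put $h=k\odot v$. Then
$k\wedge hX=(k\cdot X)\,k\wedge v$, so $\alpha(h)=-(k\wedge v)^\perp$.
Exchanging $k$ and $v$ shows that $(k\wedge v)^\perp=0$. These elements
$k\wedge v$ span $\Lambda^2V_\C$, contradicting $\g\ne\so(n)$.
\end{proof}

\begin{theorem}\label{thm:G}
Suppose that $\g\neq\so(n)$ and that $\Xi$ has codimension at least three.
Then $\cC(G,W)$ satisfies a curvature identity. Its members are therefore
special, apart from a subclass depending on functions of at most $n-2$
variables.
\end{theorem}

\begin{proof}
Work in frames of the $G$-structure. Let $b_r\in S^rV\otimes W$ be the
symmetrised derivative $\Nt^r\xi$. Take the $\gp$-component
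of~\eqref{eq:curv}, differentiate $r$ times and commute derivatives. This
shows that $w_r^\perp-\alt b_{r+1}$ is a universal polynomial in
$b_0,\dots,b_r$ and $w_0,\dots,w_{r-1}$. Put
\[
 Z_r=\{(b,w)\in(S^{r+1}V\otimes W)\oplus Y_r:w^\perp=\alt b\}.
\]
Allowing for all frames, and using analyticity, we get
\[
 d_r(\cC(G,W))\leqslant\dim\Or(n)+\dim W+\sum_{s\leqslant r}\dim Z_s .
\]

The sum $\bigoplus Z_r^*$ is a finitely generated graded $\R[k]$-module. For
$k\notin\Xi$ the map $b\mapsto\alt(k\otimes b)$ is injective on $W_\C$. So
away from $\Xi$ this module is a quotient of $Y^*$. Its fibre at a generic
null $k$ is dual to $E'_k$. Hence, for generic null $k$,
\[
 \dim Z_r=2\,(\dim E'_k)\,r^{n-2}/(n-2)!+O(r^{n-3}).
\]
The same formula holds for $\dim Y_r$, with $S_k$ in place of $E'_k$. By
Lemma~\ref{lem:proper}, we have
$d_r(\cC(G,W))<\sum_{s\leqslant r}\dim Y_s$ for large $r$. So the class
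satisfies a curvature identity, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{example}
If $W\subset\Lambda^3V$, then $\Xi\subset\{0\}$. The Einstein criterion
of~\cite[\S3]{CS} forces the intrinsic torsion to be a three-form. So
Theorem~\ref{thm:G} applies to every class that meets the criterion, whether
or not its torsion is invariant or parallel.
\end{example}

\begin{example}
For Hermitian and for almost K\"ahler structures, $\Xi$ lies in
$V^{1,0}\cup V^{0,1}$. So for $n\geqslant6$, the non-special Einstein
metrics of either type depend on functions of at most $n-2$ variables.

For closed $G_2$-structures, $W$ is the copy of $\g_2$ in $V\otimes V$, and
$\Xi\subset\{0\}$. Such a structure has negative scalar curvature wherever
its torsion is non-zero~\cite{Bryant-G2}, while special metrics in dimension
seven have $\lambda\geqslant0$. Hence Einstein metrics from closed,
non-parallel $G_2$-structures, if any exist, depend on functions of at most
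five variables.
\end{example}

\begin{thebibliography}{99}

\bibitem{Alexandrov} B.~Alexandrov, \emph{On weak holonomy}, Math. Scand.
\textbf{96} (2005).

\bibitem{AT} I.~M. Anderson and C.~G. Torre, \emph{Classification of local
generalized symmetries for the vacuum Einstein equations}, Comm. Math. Phys.
\textbf{176} (1996), 479--539.

\bibitem{AG} V.~Apostolov and P.~Gauduchon, \emph{The Riemannian
Goldberg--Sachs theorem}, Internat. J. Math. \textbf{8} (1997), 421--439.

\bibitem{Berger} M.~Berger, \emph{Sur les groupes d'holonomie homog\`ene des
vari\'et\'es \`a connexion affine et des vari\'et\'es riemanniennes}, Bull.
Soc. Math. France \textbf{83} (1955), 279--330.

\bibitem{Besse} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F. Roy, \emph{Real algebraic
geometry}, Springer, 1998.

\bibitem{Bryant-status} R.~L. Bryant, \emph{Classical, exceptional, and
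exotic holonomies: a status report}, Actes de la Table Ronde de
G\'eom\'etrie Diff\'erentielle (Luminy, 1992), Soc. Math. France, 1996,
93--165.

\bibitem{Bryant-G2} R.~L. Bryant, \emph{Some remarks on $G_2$-structures},
Proceedings of G\"okova Geometry-Topology Conference 2005, 75--109.

\bibitem{Bryant-talk} R.~L. Bryant, \emph{Families of special holonomy
metrics defined by algebraic curvature conditions}, lecture at the Simons
Center for Geometry and Physics, September 2016.

\bibitem{CMS} R.~Cleyton, A.~Moroianu and U.~Semmelmann, \emph{Metric
connections with parallel skew-symmetric torsion}, Adv. Math. \textbf{378}
(2021); arXiv:1807.00191.

\bibitem{CS} R.~Cleyton and A.~Swann, \emph{Einstein metrics via intrinsic
or parallel torsion}, Math. Z. \textbf{247} (2004), 513--528;
arXiv:math/0211446.

\bibitem{Conti} D.~Conti, \emph{Embedding into manifolds with torsion},
arXiv:0812.4186.

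\bibitem{Dencker} N.~Dencker, \emph{On the propagation of polarization sets
for systems of real principal type}, J. Funct. Anal. \textbf{46} (1982),
351--372.

\bibitem{Derdzinski} A.~Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and
Einstein manifolds of dimension four}, Compositio Math. \textbf{49} (1983),
405--433.

\bibitem{DK} D.~DeTurck and J.~Kazdan, \emph{Some regularity theorems in
Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981),
249--260.

\bibitem{FG} C.~Fefferman and C.~R. Graham, \emph{The ambient metric},
Princeton University Press, 2012.

\bibitem{Gabber} O.~Gabber, \emph{The integrability of the characteristic
variety}, Amer. J. Math. \textbf{103} (1981), 445--468.

\bibitem{Gasqui} J.~Gasqui, \emph{Sur la r\'esolubilit\'e locale des
\'equations d'Einstein}, Compositio Math. \textbf{47} (1982), 43--69.

\bibitem{Gray} A.~Gray, \emph{Weak holonomy groups}, Math. Z. \textbf{123}
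(1971), 290--300.

\bibitem{GH} A.~Gray and L.~M. Hervella, \emph{The sixteen classes of almost
Hermitian manifolds and their linear invariants}, Ann. Mat. Pura Appl.
\textbf{123} (1980), 35--58.

\bibitem{Jentsch} T.~Jentsch, \emph{The two-jet of the curvature tensor of
an Einstein manifold}, arXiv:1512.04046.

\bibitem{Kleiman} S.~L. Kleiman, \emph{The transversality of a general
translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem{Kolchin} E.~R. Kolchin, \emph{Differential algebra and algebraic
groups}, Academic Press, 1973.

\bibitem{MS} A.~Moroianu and P.~Schwahn, \emph{Submersion constructions for
geometries with parallel skew torsion}, arXiv:2409.14421.

\end{thebibliography}

\end{document}
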